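\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\begin{document}
\title[The colored Jones polynomials of arborescent knots]
{The colored Jones polynomials of arborescent knots and their Dehn surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the generalized volume conjecture with a complex parameter for arborescent knots with large weights. The range of the parameter is independent of the size of the tree. Consequently, when the tree is large compared with its weights and valences, the colored Jones polynomials give the volume and the Chern--Simons invariant of every nontrivial Dehn surgery.
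\end{abstract}
\maketitle

\section{Introduction}
Denote by $J_N(K;t)$ the $N$-colored Jones polynomial of a knot $K\subset S^3$, normalized to be $1$ for the unknot. R.~Kashaev \cite{Ka} and H.~Murakami and J.~Murakami \cite{MM} conjectured that its growth at $t=\exp(2\pi i/N)$ gives the volume of a hyperbolic knot. The Chern--Simons invariant was brought into the conjecture in \cite{MMOTY}.

One expects more. The complete structure of $S^3\setminus K$ is deformed by a complex parameter $u$, and the same parameter should deform the limit. The following prediction goes back to S.~Gukov \cite{Gu}; see also \cite{GM}.
\begin{conj}\label{conj}
Let $K$ be a hyperbolic knot. For small $u$ with $\Re u\neq0$, the exponential growth of $J_N\bigl(K;\exp((u+2\pi i)/N)\bigr)$ is given by the Neumann--Zagier potential function of $K$, and so determines the volumes and the Chern--Simons invariants of Dehn surgeries along $K$.
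\end{conj}
H.~Murakami and Y.~Yokota \cite{MY} treated the figure-eight knot, and their result was refined in \cite{Mu13,Mu26}. To our knowledge no other hyperbolic knot has been treated. Note that $|t|\ne1$ here, and that the parameter of a nontrivial surgery always satisfies $\Re u\ne0$.

Much more is known at roots of unity. T.~Ohtsuki \cite{Oh} introduced a method based on Poisson summation, Q.~Chen and S.~Zhu \cite{CZ} applied it to twist knots, and J.~Murakami \cite{JM} studied double twist knots. F.~Costantino \cite{Co} and K.~H.~Wong and T.~Yang \cite{WY} related quantum $6j$-symbols to deformations of fundamental shadow link complements. Recently C.~Shen \cite{Sh}, and Y.~Meng, B.~Wu, T.~Yang and Y.~Yang \cite{MWYY}, proved the volume conjecture for the Reshetikhin--Turaev invariants of long fillings of a fixed such complement.

In this paper we prove Conjecture~\ref{conj} for all arborescent knots whose weights exceed an absolute constant. These include all two-bridge knots with large continued fraction entries. The neighborhood of $u=0$ that we obtain depends only on a bound for the weights and valences of the tree. On the other hand the parameters of the surgeries approach $0$ as the tree grows. So for large trees we reach \emph{every} nontrivial surgery. The conjecture for arbitrary hyperbolic knots remains open, and we do not treat purely imaginary $u$.

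We sum over the vertices of the tree one at a time and show that a certain class of asymptotic behaviors reproduces itself with no loss in the constants. At each vertex we use Poisson summation as in \cite{Oh}. The apparently largest Fourier coefficient cancels by a reflection symmetry, a mechanism found at roots of unity in \cite{CM,CZ,Sh,MWYY}. In our setting the symmetry is exact, because we interpolate the $6j$-symbol by a $q$-Racah polynomial.

\section{Main result}
We first recall what we need from \cite{Th,NZ,Yo}.

Let $X$ be an oriented cusped hyperbolic three-manifold. Choose a basis of each cusp, and let $u_j,v_j$ be its logarithmic holonomies, which vanish at the complete structure. We orient the bases so that $\Im(\partial v_j/\partial u_j)>0$ there. The $u_j$ are coordinates on the deformation space, and the potential function $\Phi$ is defined by $\partial\Phi/\partial u_j=2v_j$ and $\Phi(0)=0$. We write $\lambda(\gamma)$ for the complex length of a closed geodesic $\gamma$.

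\begin{thm}[W.~Thurston, T.~Yoshida, W.~Neumann]\label{thm:Y}
Suppose that $X$ has an ideal triangulation whose shapes extend holomorphically, with positive imaginary parts, to a polydisc about $0$ in the variables $u_j$. Take a point of the polydisc at which every cusp satisfies either $u_j=0$ or $r_ju_j+s_jv_j=2\pi i$ with coprime integers $r_j,s_j$. Then the corresponding Dehn filling $X'$ is hyperbolic, and with $\gamma_j$ the cores of the solid tori,
\[
\Vol(X')+i\CS(X')\equiv\Vol(X)+i\CS(X)+\frac{\Phi-\sum u_jv_j}{4i}-\frac\pi2\sum\lambda(\gamma_j)
\mod\pi^2i\Z.
\]
\end{thm}
Near $0$ the formula is \cite[Theorem~2]{Yo}. It holds on the whole polydisc by analytic continuation of Neumann's expression in terms of the shapes \cite[Theorem~1]{Ne92}, \cite[\S14]{Ne04}. For a knot we use the meridian and the preferred longitude, and write $u$, $v(u)$ and $\Phi(u)$.

We define $J_N$ by the Kauffman bracket with $t=A^4$, a positive curl on one strand being $-A^3$. We give $S^3$ the orientation for which adding a positive curl to a framing adds $u$ to its holonomy. The opposite orientation goes with the convention $t=A^{-4}$.

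Now we describe our knots. Let $T$ be a finite rooted planar tree with $E\ge1$ edges and an integer weight $p_a$ at each vertex $a$. Let $d_a$ be the valence of $a$. We multiply two-string tangles by stacking, and denote by $\tau$ the positive half twist and by $\rot$ the rotation through a right angle. If $b_1,\dots,b_k$ are the children of $a$, we put
\[
Y_a:=\tau^{p_a}\rot(Y_{b_1})\cdots\rot(Y_{b_k}).
\]
The arborescent link $K(T)$ is obtained by closing the tangle of the root like a braid. It bounds a plumbing of bands with $p_a$ half twists.

Our main result is the following.
\begin{thm}\label{thm:main}
There is a constant $P$ such that for every $Q\ge P$ there is $\varepsilon>0$ with the following property. Suppose that $K=K(T)$ is a knot and that
\begin{equation}\label{eq:PQ}
P\le\sqrt{p_a^2+d_a^2}\le Q\qquad\text{for every vertex $a$.}
\end{equation}
Then $K$ is hyperbolic, and $v$ and $\Phi$ extend holomorphically to $|u|<\varepsilon$. If $|u|<\varepsilon$ and $\Re u\ne0$, then
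\[
J_N\Bigl(K;\exp\frac{u+2\pi i}{N}\Bigr)
\underset{N\to\infty}{\sim}
C(u)\sqrt N\,\exp\Bigl(\frac{N\,H(u)}{u+2\pi i}\Bigr)
\]
with $C(u)\neq0$. Here, $\sigma$ being the sign of $\Re u$,
\[
H(u)=H_0+\frac{\Phi(u)}4+\sigma\pi iu,
\]
and the constant $H_0$ satisfies
\[
H_0/i\equiv\Vol(S^3\setminus K)+i\CS(S^3\setminus K)\mod\pi^2i\Z.
\]
\end{thm}
\begin{rem}
For $\Re u>0$ we get $dH/du=v/2+\pi i$, as in \cite{MY}. The asymptotic formula determines $H$ only modulo $2\pi i(u+2\pi i)$. So the same equation can be arranged for $\Re u<0$, at the cost of replacing $H_0$ with $H_0-4\pi^2$.

Condition \eqref{eq:PQ} allows small weights at vertices of large valence. For example it covers pretzel knots with many long columns.
\end{rem}

Let $K_{r/s}$ be the result of $r/s$-surgery along $K$, where $r$ and $s>0$ are coprime, and let $\gamma$ be the core of its solid torus.
\begin{cor}\label{cor}
Let $K$ be as in Theorem~\ref{thm:main}, and suppose that $E\ge4\pi/\varepsilon$. Then for every $r/s$ the equation $ru+sv(u)=2\pi i$ has a solution with $|u|<\varepsilon$ and $\Re u>0$, the manifold $K_{r/s}$ is hyperbolic, and
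\[
\Vol(K_{r/s})+i\CS(K_{r/s})\equiv\frac{H(u)}{i}-\pi u-\frac{uv}{4i}-\frac\pi2\lambda(\gamma)\mod\pi^2i\Z.
\]
Without the assumption on $E$, this holds for all but finitely many $r/s$.
\end{cor}

\section{Limits of the colored Jones polynomials}
Fix a small $u$ with $\Re u\neq0$ and put
\[
h:=\frac{2\pi-iu}{N},\qquad \nu:=\frac1h=\frac{iN}{u+2\pi i},\qquad A:=e^{ih/4},\qquad[k]:=\frac{\sin(kh/2)}{\sin(h/2)}.
\]
Then $t=e^{ih}=\exp((u+2\pi i)/N)$. Since $2\pi\nu=N+iu\nu$, we have
\begin{equation}\label{eq:dual}
e^{2\pi^2i\nu}=(-1)^Ne^{-\pi u\nu},\qquad\Re(u\nu)=\frac{2\pi N\Re u}{|2\pi-iu|^2}.
\end{equation}
We call the points $\varphi_l:=h(l+\frac12)-\pi$ with $0\le l<N$ the \emph{nodes}. They lie within distance $|u|$ of $[-\pi,\pi]$. Define $R(\varphi,\psi):=\sum_{k=0}^{N-1}R_k(\varphi,\psi)$, where
\[
R_k(\varphi,\psi):=\prod_{j=1}^k
\frac{\bigl(2\cos h(j-\frac12)+2\cos\varphi\bigr)\bigl(2\cos h(j-\frac12)+2\cos\psi\bigr)}
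{(2-2\cos hj)(2\cosh u-2\cos hj)}.
\]
This function is entire and even in each variable.

We use the following facts from skein theory \cite{KL}. Color each string with the Jones--Wenzl idempotent on $N-1$ strands. The unknot has value $\Delta:=(-1)^{N-1}[N]$, and a positive curl has value $(-1)^{N-1}A^{N^2-1}$. The algebra of two-string tangles has a basis of orthogonal idempotents $e_0,\dots,e_{N-1}$, where $e_l$ passes through the color $2l$. The closure of $e_l$ is $\tr e_l=[2l+1]$, and
\[
\tau e_l=(-1)^{N-1-l}A^{2l(l+1)-(N^2-1)}e_l.
\]
The next lemma is a case of the well known relation between quantum $6j$-symbols and $q$-Racah polynomials.
\begin{lem}\label{lem:rot}
We have $\rot(e_l)=\Delta^{-1}[2l+1]\sum_{m}R(\varphi_l,\varphi_m)e_m$.
\end{lem}
\begin{proof}
Write $\rot(e_l)=\sum_mM_l(m)e_m$. A loop around both strings acts on $e_m$ by $2\cos\varphi_m$, and these values are distinct. Its $j$th power crosses the line separating the strings $2j$ times, so it lies in the span of $\rot(e_0),\dots,\rot(e_j)$. Comparing dimensions, we see that $M_l(m)$ is a polynomial of degree $l$ in $\cos\varphi_m$.

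The form $\tr(YY')$ is invariant under $\rot$, since $\rot^2$ fixes each $e_l$. Hence the $M_l$ are orthogonal for the weight $[2m+1]$ on $0\le m<N$. Moreover $M_l(0)=[2l+1]/\Delta$, since $e_0=\rot(1)/\Delta$. The orthogonal polynomials for this weight with value $1$ at $m=0$ are the $q$-Racah polynomials \cite[\S7.2]{GR}
\[
{}_4\phi_3\bigl(t^{-l},t^{l+1},t^{-m},t^{m+1};\,t,t^{N+1},t^{1-N};\,t,t\bigr),
\]
and the $k$th term of this series is $R_k(\varphi_l,\varphi_m)$.
\end{proof}

In our variables the eigenvalue of $\tau$ and the value of the curl are
\[
-ie^{ih/8}\exp\Bigl(i\nu\Bigl(\frac{\varphi_l^2}2+\frac{u^2}4+\frac{\pi^2}2\Bigr)\Bigr)
\quad\text{and}\quad
-e^{-ih/4}\exp\Bigl(-i\nu\Bigl(\frac{u^2}4+\pi^2\Bigr)\Bigr),
\]
and $[2l+1]/\Delta=(-1)^N\sin\varphi_l/\sin(iu/2)$. For a vertex $a$ other than the root we define an even entire function by
\begin{equation}\label{eq:F}
F_a(\psi):=\sum_{l=0}^{N-1}\sin\varphi_l\;e^{i\nu p_a\varphi_l^2/2}\,R(\varphi_l,\psi)\prod_{b\text{ child of }a}F_b(\varphi_l).
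\end{equation}
Let $Z_N$ be the same sum for the root, with the factor $R$ omitted. Let $w$ be the writhe of the diagram, and put
\[
\kappa(u):=\Bigl(\frac{u^2}4+\frac{\pi^2}2\Bigr)\sum_ap_a+\Bigl(\frac{u^2}4+\pi^2\Bigr)w.
\]
Lemma~\ref{lem:rot} gives
\begin{equation}\label{eq:J}
J_N(K;t)=(-1)^{N(E+1)}\,C_N\,e^{i\nu\kappa(u)}Z_N,
\end{equation}
where $C_N$ has a nonzero limit.

We will choose absolute constants $c,\delta_0,\delta,P$ in this order, and then $\varepsilon$ depending on $Q$. Limits are taken as $N\to\infty$ with $u$ fixed and $|u|<\varepsilon$. The letter $\eta$ stands for positive numbers that can be made as small as we like by decreasing $\varepsilon$, \emph{independently of $T$}. Inequalities are meant for large $N$.

Let $\Cl(x):=-\int_0^x\log|2\sin(y/2)|\,dy$ be the Clausen function. It is odd and $2\pi$-periodic, and we continue it holomorphically from $(0,2\pi)$. Put $V_0:=8\Cl(\pi/2)$, which is twice the volume of the regular ideal octahedron. We start with a bound for all the terms $R_k$. The function
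\[
L(x,\varphi,\psi):=\int_0^x\log\left|\frac{(2\cos y+2\cos\varphi)(2\cos y+2\cos\psi)}{(2-2\cos y)^2}\right|dy
\]
is continuous on $[0,2\pi]\times\C^2$.

\begin{lem}\label{lem:global}
For $0\le k<N$ and $|\varphi|,|\psi|\le4$ we have
\[
|R_k(\varphi,\psi)|\le\exp\bigl(|\nu|\,(L(2\pi k/N,\varphi,\psi)+\eta)\bigr).
\]
There is $c\in(0,1/25]$ such that for $\varphi,\psi\in[-\pi,\pi]$,
\[
L(x,\varphi,\psi)\le V_0-c\bigl((x-\pi/2)^2+\varphi^2+\psi^2\bigr).
\]
\end{lem}
\begin{proof}
The number $|h|\log|R_k|$ is a Riemann sum along the segment from $0$ to $2\pi-iu$. For the numerator we bound $\log|z|$ by the continuous function $\log(|z|+\eta)$. Since $\Re u\ne0$, the denominator vanishes on the segment only at its ends, so its Riemann sums converge uniformly in $k$. Logarithmic singularities are uniformly integrable, so the resulting integrals tend to $L$ uniformly as $u,\eta\to0$. This proves the first inequality.

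For real $\varphi,\psi$ we have $L=4\Cl(x)+G(x,\varphi)+G(x,\psi)$, where
\[
G(x,\varphi):=\Cl(\pi-x+\varphi)+\Cl(\pi-x-\varphi).
\]
For $x,\varphi\in(0,\pi)$,
\[
\frac{\partial G}{\partial\varphi}=\log\left|\frac{\cos((x+\varphi)/2)}{\cos((x-\varphi)/2)}\right|<0.
\]
Hence $-2\Cl(x)\le G(x,\varphi)\le2\Cl(\pi-x)$, and so
\[
0\le L\le4\Cl(x)+4\Cl(\pi-x)\qquad(0\le x\le\pi).
\]
The right side has derivative $4\log\cot(x/2)$. Since $L(2\pi-x,\varphi,\psi)=-L(x,\varphi,\psi)$, we have $L\le0$ for $x\ge\pi$. Therefore the maximum $V_0$ is attained only at $(\pi/2,0,0)$. The Hessian there is diagonal with entries $-4,-1,-1$, and the second inequality follows.
\end{proof}

Next we put
\begin{multline*}
W(\theta):=2\Cl(\theta)+\Cl(\theta+iu)+\Cl(\theta-iu)\\
+\sum_{\pm}\bigl(\Cl(\pi-\theta\pm\varphi)+\Cl(\pi-\theta\pm\psi)\bigr).
\end{multline*}
For small $\varphi,\psi,u$ it has a nondegenerate critical point near $\pi/2$. Let $S(\varphi,\psi,u)$ be the critical value; we often omit $u$. It is holomorphic and even in each variable, and
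\[
S=V_0-\tfrac12(\varphi^2+\psi^2-u^2)+\cdots.
\]
So if $\delta_0$ is small, then for $|\varphi|,|\psi|,|u|\le\delta_0$,
\begin{equation}\label{eq:S}
|\partial_\varphi S+\varphi|\le\frac{|\varphi|}{100},\qquad
|\partial_\psi S+\psi|\le\frac{|\psi|}{100},\qquad
|\partial_uS-u|\le\frac{|u|}{100}.
\end{equation}

We use Poisson summation in the following form, a consequence of the residue theorem. Let $x_0<x_1$ be half-integers, and let $\Gamma_\pm$ be the upper and lower halves, from $x_0$ to $x_1$, of the boundary of a rectangle on which $g$ is holomorphic. Then for any integer $M\ge0$,
\begin{equation}\label{eq:Poisson}
\sum_{x_0<l<x_1}g(l)=\sum_{|m|\le M}\int_{x_0}^{x_1}g(x)e^{2\pi imx}dx
+\sum_\pm\int_{\Gamma_\pm}\frac{g(x)e^{\pm2\pi i(M+1)x}}{1-e^{\pm2\pi ix}}dx.
\end{equation}
The denominators are bounded away from $0$ if $\Gamma_\pm$ have height at least $1$.

\begin{lem}\label{lem:R}
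If $\delta_0$ and $\varepsilon$ are small, then uniformly for $|\varphi|,|\psi|\le\delta_0$,
\[
R(\varphi,\psi)=\nu^{-1/2}e^{-\sigma\pi u\nu}e^{\nu S(\varphi,\psi)}\bigl(B(\varphi,\psi)+o(1)\bigr),
\]
where $B$ is continuous and nowhere zero.
\end{lem}
\begin{proof}
Choose a small $\rho>0$ so that $|W'|\le1$ and $\Re W''\le-1$ on the disc $|\theta-\pi/2|\le2\rho$ for all small $\varphi,\psi,u$. We take $\delta_0$ small compared with $\rho$.

Let $\theta=hk$ lie in this disc. By the midpoint rule and Stirling's formula,
\begin{align*}
\prod_{j=1}^k\bigl(2\cos h(j-\tfrac12)+2\cos\varphi\bigr)&\sim e^{\nu(\Cl(\pi-\theta+\varphi)+\Cl(\pi-\theta-\varphi))},\\
\prod_{j=1}^k(2-2\cos hj)&\sim4\pi\nu\sin(\theta/2)\,e^{-2\nu\Cl(\theta)}.
\end{align*}
The function $2\cosh u-2\cos y=4\sin\frac{y+iu}2\sin\frac{y-iu}2$ has no zero on the segment from $0$ to $\theta$. So the trapezoidal rule gives
\[
\prod_{j=1}^k(2\cosh u-2\cos hj)\sim\Bigl(\frac{\cosh u-\cos\theta}{\cosh u-1}\Bigr)^{1/2}
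\exp\Bigl(\nu\sum_\pm\bigl(\Cl(\pm iu)-\Cl(\theta\pm iu)\bigr)\Bigr),
\]
where $\Cl$ is continued along the segments from $\theta\pm iu$ to $\pm iu$. These are parallel to $h$, and $\Im(iu/h)$ has sign $\sigma$ by \eqref{eq:dual}. Thus the continued logarithms satisfy $\log(iu)-\log(-iu)=\sigma\pi i$. Since $\Cl(z)+z\log z$ is odd and holomorphic near $0$, we obtain $\Cl(iu)+\Cl(-iu)=\sigma\pi u$. Therefore
\begin{equation}\label{eq:Rk}
R_k=\nu^{-1}e^{-\sigma\pi u\nu}e^{\nu W(\theta)}\bigl(B_0(\theta)+o(1)\bigr)
\end{equation}
with $B_0$ holomorphic and nowhere zero.

To move contours we need a holomorphic interpolation. The logarithm of Faddeev's quantum dilogarithm \cite{Fa} (see \cite{Mu13} for complex $h$), after adding a quadratic polynomial, is a holomorphic function $D_h$ on $0<\Re z<2\pi$ such that
\[
e^{D_h(z-h/2)-D_h(z+h/2)}=2\sin(z/2),\qquad D_h(z)=\nu\Cl(z)+O(h)
\]
locally uniformly. Each $R_k/R_{k-1}$ is a ratio of eight such sines. Hence for a fixed $k_0$ in our range, $R_k/R_{k_0}$ extends to a holomorphic function of $\theta$, and the resulting extension of $R_k$ satisfies \eqref{eq:Rk} on the whole disc.

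By Lemma~\ref{lem:global} and continuity, the terms with $|2\pi k/N-\pi/2|\ge\rho$ are at most $\exp(|\nu|(V_0-c\rho^2/2))$. To the others we apply \eqref{eq:Poisson} with $M=0$ and paths of height $\rho|\nu|$. Since $|W'|\le1<2\pi$, the integrals over $\Gamma_\pm$ obey the same bound. These contributions are negligible, because $S$ is close to $V_0$. We move the remaining integral to the horizontal line through the critical point. The connecting segments are again negligible, and $\Re(\nu W)$ is strictly concave along the line. Laplace's method completes the proof.
\end{proof}

Now we define the class that is preserved by \eqref{eq:F}. Let $\delta>0$ be small compared with $\delta_0$, and put $c_1:=c\delta^2/2\le\delta^2/50$. A holomorphic function $f$ on $|\varphi|\le\delta$ is a \emph{phase} if it is even and
\[
f(0)=0,\qquad|f'(\varphi)+\varphi|\le|\varphi|/100.
\]
A sequence $g_N$ of even entire functions is \emph{admissible with phase $f$} if
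\begin{enumerate}
\item[(A1)] $g_N(\varphi)=e^{\nu f(\varphi)}(B(\varphi)+o(1))$ uniformly on $|\varphi|\le\delta$, with $B$ continuous and nowhere zero, and
\item[(A2)] $|g_N(\varphi_l)|\le e^{-c_1|\nu|}$ at all nodes with $|\varphi_l|\ge\delta$.
\end{enumerate}
In particular $|g_N|\le e^{\eta|\nu|}$ at every node.

\begin{lem}\label{lem:adm}
The sequence $R(\cdot,\psi)/R(0,\psi)$ is admissible with phase $S(\cdot,\psi)-S(0,\psi)$, uniformly for $|\psi|\le\delta$. Moreover, for all nodes $\varphi_l,\varphi_m$ with $|\varphi_m|\ge\delta$,
\begin{equation}\label{eq:far}
|R(\varphi_l,\varphi_m)|\le e^{-(2c_1-\eta)|\nu|}\,|R(0,0)|.
\end{equation}
\end{lem}
\begin{proof}
Lemma~\ref{lem:R} and \eqref{eq:S} give (A1), and also (A2) for $\delta\le|\varphi_l|\le\delta_0$, since the nodes are nearly real. If $|\varphi_l|\ge\delta_0$ and $\delta$ is small, then $L(x,\varphi_l,\psi)\le V_0-c\delta_0^2/2$ while $|S(0,\psi)-V_0|\le c\delta_0^2/4$. So (A2) follows from Lemma~\ref{lem:global}. The same lemma gives \eqref{eq:far}, since $|R(0,0)|\ge e^{(V_0-\eta)|\nu|}$.
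\end{proof}

The following proposition evaluates the sum at one vertex.
\begin{prop}\label{prop:vertex}
If $P$ is large, the following holds. Let $f_1,\dots,f_d$ be phases, $d\ge1$, let $p\in\Z$, and suppose that $\Lambda:=d-ip$ satisfies $|\Lambda|\ge P$. Put $\Psi(\varphi):=\sum_jf_j(\varphi)+ip\varphi^2/2$.
\begin{enumerate}
\item[(i)] The function $\Psi(\varphi)+2\pi i\varphi$ has a unique critical point $\varphi_*$ in $|\varphi|<\delta$. It is nondegenerate, $|\varphi_*|\le7/|\Lambda|$, and the critical value $\chi$ satisfies $|\chi|\le c_1/4$.
\item[(ii)] Suppose that $|\Lambda|\le Q$, that $\varepsilon$ is small depending only on $Q$, and that $g_{j,N}$ is admissible with phase $f_j$. Then
\[
\sum_{l=0}^{N-1}\sin\varphi_l\;e^{i\nu p\varphi_l^2/2}\prod_{j=1}^dg_{j,N}(\varphi_l)
=(-1)^N\nu^{1/2}e^{\sigma\pi u\nu}e^{\nu\chi}(B_*+o(1))
\]
with $B_*\ne0$. If the data depend continuously on a compact parameter and are uniformly admissible, then the estimate is uniform and $B_*$ is continuous.
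\end{enumerate}
\end{prop}
\begin{proof}
We have $\Psi'(\varphi)=-\varphi\,(\Lambda+d\,\zeta(\varphi))$ with $|\zeta|\le1/100$. By Rouch\'e's theorem $\Psi'+2\pi i$ has exactly one zero, and $\varphi_*=2\pi i/(\Lambda+d\,\zeta(\varphi_*))$. Hence $|\varphi_*|\le7/|\Lambda|$ and $|\chi|\le70/|\Lambda|$, which proves (i). The same formula shows that $y_*:=\Im\varphi_*$ satisfies
\begin{equation}\label{eq:y}
6d/|\Lambda|^2\le y_*\le7d/|\Lambda|^2.
\end{equation}

For (ii) we write the summand as $g(\varphi_l)$. Note that $g$ is an \emph{odd} entire function. The asserted main term has modulus at least $e^{-(c_1/4+\eta)|\nu|}$, so we may neglect terms that are at most $e^{-(c_1-\eta)|\nu|}$. By (A1) and (A2) this applies to the nodes with $|\varphi_l|\ge\delta/2$.

To the other nodes we apply \eqref{eq:Poisson} with $M=\lceil Q\rceil$ and paths of height $\delta|\nu|/4$. Since $|\Psi'|\le2Q<2\pi(M+1)-1$, the integrals over $\Gamma_\pm$ are negligible. Moving the ends of the remaining integrals to $\pm\delta/2$ also causes a negligible error. Since $l=\nu(\varphi_l+\pi)-1/2$, it follows from \eqref{eq:dual} that our sum is, up to negligible terms,
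\[
\nu\sum_{|m|\le M}(-1)^{m(N+1)}e^{-m\pi u\nu}I_m,\qquad
I_m:=\int_{-\delta/2}^{\delta/2}g(\varphi)e^{2\pi im\nu\varphi}\,d\varphi.
\]
Because $g$ is odd, $I_0=0$ and $I_{-m}=-I_m$.

For $m\ge1$ we move the path to the line $\Im\varphi=y_*$. On the two vertical sides \eqref{eq:y} gives
\[
\Re(\Psi+2\pi im\varphi)\le-\frac{d\delta^2}{10}+\frac{|p|\delta y_*}2
\le-\frac{d\delta^2}{10}+\frac{4d\delta}{|\Lambda|}\le-2c_1
\]
for large $P$, so these sides are negligible. Cauchy's estimate gives $|f_j''+1|\le1/25$ on $|\varphi|\le3\delta/4$. The term $ip$ in $\Psi''$ is purely imaginary, so $\Re\Psi''\le-9d/10$. Hence along the horizontal line $\Re(\Psi+2\pi i\varphi)$ is strictly concave with its maximum at $\varphi_*$. The same is true of $\Re(\nu(\Psi+2\pi i\varphi))$ if $\varepsilon$ is small compared with $1/Q$. Laplace's method gives
\[
I_1=\nu^{-1/2}e^{\nu\chi}(B_1+o(1)),
\]
and $B_1\ne0$ since $\sin\varphi_*\ne0$.

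For $2\le m\le M$ the integrand on the horizontal line is at most
\[
\exp\bigl(|\nu|(\Re\chi-2\pi y_*+\eta)\bigr).
\]
As $y_*\ge6/Q^2$ and $|e^{\pm m\pi u\nu}|\le e^{\eta|\nu|}$, these terms are exponentially smaller than the main term when $\varepsilon$ is small. Finally the terms $m=\pm1$ give $(-1)^N\nu\,(e^{\pi u\nu}-e^{-\pi u\nu})I_1$, and $e^{\sigma\pi u\nu}$ dominates by \eqref{eq:dual}. All the estimates are uniform in the parameter.
\end{proof}

We can now sum over the whole tree. Attach a variable $z_a$ to each vertex and put
\[
U(z,u):=\sum_{\text{edges }ab}S(z_a,z_b,u)+\frac i2\sum_ap_az_a^2+i\kappa(u).
\]
\begin{thm}\label{thm:limit}
Assume \eqref{eq:PQ}. There are holomorphic functions $z_a(u)$ on $|u|<\varepsilon$ with
\begin{equation}\label{eq:crit}
|z_a(u)|\le7/P,\qquad\frac{\partial U}{\partial z_a}(z(u),u)=-2\pi i,
\end{equation}
such that, putting $\Omega(u):=U(z(u),u)+2\pi i\sum_az_a(u)$, we have for $\Re u\ne0$
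\[
J_N(K;t)\sim C(u)\sqrt N\,e^{\nu(\Omega(u)+\sigma\pi u)},\qquad C(u)\ne0.
\]
\end{thm}
\begin{proof}
We show by induction from the leaves that $F_a(0)\neq0$ for large $N$ and that $F_a/F_a(0)$ is admissible with some phase $f_a$.

Let $|\psi|\le\delta$. After division by $R(0,\psi)\prod_bF_b(0)$, the sum \eqref{eq:F} contains exactly $d_a$ admissible factors. So Proposition~\ref{prop:vertex} applies with
\[
\Psi(\varphi)=S(\varphi,\psi)-S(0,\psi)+\sum_bf_b(\varphi)+ip_a\varphi^2/2.
\]
Let $\varphi^*_a(\psi)$ and $\chi_a(\psi)$ be the critical point and the critical value. By uniqueness they are holomorphic and even in $\psi$. With Lemma~\ref{lem:R} we get
\begin{equation}\label{eq:step}
F_a(\psi)=(-1)^Ne^{\nu(S(0,\psi)+\chi_a(\psi))}\bigl(B_a(\psi)+o(1)\bigr)\prod_bF_b(0),
\end{equation}
where $B_a$ is continuous and nowhere zero. Put
\[
f_a(\psi):=S(0,\psi)+\chi_a(\psi)-S(0,0)-\chi_a(0).
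\]
Then
\begin{equation}\label{eq:f}
f_a'(\psi)=(\partial_\psi S)(\varphi^*_a(\psi),\psi).
\end{equation}
So $f_a$ is a phase by \eqref{eq:S}, and (A1) holds.

At a node with $|\varphi_m|\ge\delta$ we estimate \eqref{eq:F} term by term. The Gaussian factor and the product of the fewer than $Q$ factors $F_b/F_b(0)$ are at most $e^{\eta|\nu|}$. Thus \eqref{eq:far} and \eqref{eq:step} give
\[
|F_a(\varphi_m)/F_a(0)|\le\exp\bigl(|\nu|(-2c_1+|\chi_a(0)|+\eta)\bigr)\le e^{-c_1|\nu|}.
\]
This is (A2). The induction is complete, and the same $P$ and $\varepsilon$ have served at every vertex.

At the root $o$ we apply Proposition~\ref{prop:vertex} to the $d_o$ children, and obtain a critical point $z_o$ with value $\chi_o$. Multiplying the formulas \eqref{eq:step} at $\psi=0$ and using \eqref{eq:J}, we get the asserted asymptotic formula with
\[
\Omega=i\kappa(u)+\chi_o+\sum_{a\ne o}\bigl(S(0,0)+\chi_a(0)\bigr).
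\]
Define $z_b:=\varphi^*_b(z_a)$ whenever $b$ is a child of $a$. Then \eqref{eq:crit} follows from \eqref{eq:f}. Substituting the definitions of the $f_b$ successively, we find $\Omega=U+2\pi i\sum z_a$. The construction of $f_a$ and $z_a$ uses only part (i) of the proposition, so it is holomorphic in $u$ on the whole disc.
\end{proof}

\section{Proof of the main theorem}
It remains to identify $\Omega$ geometrically, again with constants independent of $T$. We begin with one edge. That a $6j$-symbol gives the volume of a truncated tetrahedron is known \cite{Co}; for our function $S$ it can be checked directly.

\begin{lem}\label{lem:tet}
For small $\varphi,\psi,\beta>0$, consider the truncated hyperideal tetrahedron with dihedral angles $\varphi$ and $\psi$ at two opposite edges and $\beta$ at the other four. Let $\ell,\ell',\ell_0$ be the corresponding edge lengths. Then $S=S(\varphi,\psi,2i\beta)$ satisfies
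\[
\frac{\partial S}{\partial\varphi}=-\ell,\qquad\frac{\partial S}{\partial\psi}=-\ell',\qquad\frac{\partial S}{\partial\beta}=-4\ell_0.
\]
\end{lem}
\begin{proof}
Put $x:=\sin\frac\varphi2$, $y:=\cos\frac\varphi2$, $x':=\sin\frac\psi2$, $y':=\cos\frac\psi2$. The equation $W'(\theta)=0$ reads
\[
(\cos\theta+\cos\varphi)(\cos\theta+\cos\psi)=(1-\cos\theta)(\cos2\beta-\cos\theta),
\]
that is, $\tan^2(\theta/2)=y^2y'^2/(\cos^2\beta-x^2x'^2)$.

In Minkowski space take orthonormal spacelike vectors $\mathbf e_1,\mathbf e_2$. In the plane orthogonal to them take unit spacelike vectors $\mathbf e,\mathbf e'$ with inner product $-\cosh D$, where $\cosh D=\cos\beta/(xx')$, and future unit timelike vectors $\mathbf n\perp\mathbf e$, $\mathbf n'\perp\mathbf e'$. The faces have unit normals $x\mathbf e\pm y\mathbf e_1$ and $x'\mathbf e'\pm y'\mathbf e_2$. So the truncating planes are polar to
\[
\mathbf n\pm(x'/y')\sinh D\;\mathbf e_2\qquad\text{and}\qquad\mathbf n'\pm(x/y)\sinh D\;\mathbf e_1.
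\]
Computing the distances between these planes, we get
\[
\tanh\frac\ell2=\tan\frac\theta2\tan\frac\varphi2,\qquad\tanh\ell_0=\tan\beta\cot\frac\theta2.
\]
The lemma follows, since
\[
\frac{\partial W}{\partial\varphi}=\log\frac{\cos((\theta+\varphi)/2)}{\cos((\theta-\varphi)/2)},\qquad
\frac{\partial W}{\partial\beta}=-2\log\frac{\sin(\theta/2+\beta)}{\sin(\theta/2-\beta)}.\qedhere
\]
\end{proof}

For each vertex $a$ let $O_a$ be a circle around the band of $a$, and put
\[
X:=S^3\setminus\Bigl(K\cup\bigcup_aO_a\Bigr).
\]
Let $\alpha_a$ be the longitude of $O_a$ and $m_a$ its meridian. Filling all the $m_a$ gives back $S^3\setminus K$.

Each edge of $T$ determines a Conway sphere, and $d_a$ of these spheres are arranged around the band of $a$. We cut $X$ along twice-punctured discs bounded by $O_a$, one between each two consecutive spheres. This leaves one block for each edge $ab$. It is a thickened Conway sphere whose two sides are divided into pairs of pants by $\alpha_a$ and $\alpha_b$, which meet twice. So the block is the double of a truncated tetrahedron along its hexagonal faces, with the six edges removed. Two opposite edges correspond to $O_a$ and $O_b$, and the other four to $K$. The half twists change only the gluing of the pairs of pants.

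Thus $X$ is a fundamental shadow link complement. We use the following facts about such manifolds \cite{Co,WY}; see also \cite[\S2.3]{MWYY}. The complete structure consists of two regular ideal octahedra in each block. The Chern--Simons invariant is $\pi^2/2$ times the number of half twists, modulo $\pi^2$. Hence
\begin{equation}\label{eq:U0}
U(0,0)\equiv\Vol(X)+i\CS(X)\mod\pi^2i\Z.
\end{equation}
Moreover, the nearby structures in which the curves around the edges have purely imaginary holonomy are obtained by gluing doubles of truncated hyperideal tetrahedra.

We divide each octahedron into four ideal tetrahedra. As coordinates on the deformation space of $X$ we take the holonomy $u$ of the meridian of $K$ and the holonomies $2iz_a$ of the curves $\alpha_a$.

\begin{lem}\label{lem:geom}
There is an absolute constant $\delta_1>0$ such that the shapes of the tetrahedra extend holomorphically, with positive imaginary parts, to the polydisc $|u|,|z_a|<\delta_1$. On this polydisc the holonomy of $m_a$ is $\partial U/\partial z_a$, and that of the preferred longitude of $K$ is $2i\,\partial U/\partial u$.
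\end{lem}
\begin{proof}
First let $z_a>0$ and $u=2i\beta$ with $\beta>0$, all small. The block of $ab$ is then the double of the tetrahedron of Lemma~\ref{lem:tet} with $\varphi=z_a$ and $\psi=z_b$. The shape of an ideal tetrahedron in this block is a cross-ratio of endpoints of lifts of its six singular geodesics. So it depends only on $(z_a,z_b,\beta)$ and on a choice of direction along each of the six geodesics. By the identity theorem, every shape is one of finitely many universal holomorphic germs in $(z_a,z_b,u)$. We choose $\delta_1\le\delta_0$ so that all these germs converge and have positive imaginary parts. The gluing equations hold on the whole polydisc by analytic continuation.

It suffices to check the holonomies for the real parameters above. If there are no half twists, $m_a$ runs along the edges that correspond to $O_a$, and the blackboard longitude of $K$ runs along the other edges. Each holonomy is minus the sum of the lengths of these edges. By Lemma~\ref{lem:tet} we get $\sum_b\partial_{z_a}S(z_a,z_b)$ and $2i\sum_{ab}\partial_uS(z_a,z_b)$.

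As a mapping class of a pair of pants, a positive curl is the Dehn twist along one inner boundary curve. By our orientation convention, the Dehn twist along a boundary curve adds the holonomy of that curve to the holonomy of the transverse curve. With the blackboard framing, $\tau$ is half of the Dehn twist along the outer boundary, composed with half of the inverse twist along each of the two inner ones. So $\tau^{p_a}$ adds $ip_az_a$ to the holonomy of $m_a$, and $-p_au$ to that of the longitude. Passing to the preferred longitude adds $-wu$. These are exactly the contributions of the remaining terms of $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $7/P<\delta_1$ and $\varepsilon<\delta_1$. By Lemma~\ref{lem:geom}, the potential function of $X$, for the bases $(\alpha_a,m_a)$ and the meridian and longitude of $K$, is $4i(U-U(0,0))$.

By \eqref{eq:crit}, every $m_a$ has holonomy $-2\pi i$ at $(z(u),u)$. So these points give a holomorphic family of hyperbolic structures on $S^3\setminus K$, which is complete at $u=0$ and has meridian holonomy $u$. In particular $K$ is hyperbolic, and
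\begin{equation}\label{eq:v}
v(u)=2i\frac{\partial U}{\partial u}(z(u),u)=2i\,\Omega'(u),\qquad\Phi(u)=4i\bigl(\Omega(u)-\Omega(0)\bigr).
\end{equation}

Since $\Im z_a>0$ by \eqref{eq:y}, the geodesic $O_a$ has complex length $-2iz_a$. Its contribution to the last two sums in Theorem~\ref{thm:Y} is therefore
\[
-\frac{(2iz_a)(-2\pi i)}{4i}-\frac\pi2(-2iz_a)=2\pi iz_a.
\]
Together with \eqref{eq:U0} this shows that
\[
\Vol(S^3\setminus K)+i\CS(S^3\setminus K)\equiv\Omega(0)\mod\pi^2i\Z.
\]
As $\nu=iN/(u+2\pi i)$, Theorem~\ref{thm:limit} gives the required formula with $H(u)=i\Omega(u)+\sigma\pi iu$ and $H_0=i\Omega(0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Write $v(u)=u\,\omega(u)$, and put $\omega_0:=2iE-w-\sum_ap_a$. By \eqref{eq:S} and \eqref{eq:v} we have $|\omega(u)-\omega_0|\le E/50$ on $|u|<\varepsilon$. Hence $\Im\omega(u)>0$ and
\[
|r+s\,\omega(u)|\ge\tfrac12|r+s\omega_0|\ge E.
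\]
Therefore $|r+s\,\omega(u)|\ge4\pi/\varepsilon$ on the disc for all $r/s$ if $E\ge4\pi/\varepsilon$, and for all but finitely many $r/s$ in general. In that case the map
\[
u\mapsto\frac{2\pi i}{r+s\,\omega(u)}
\]
sends the disc $|u|\le\varepsilon/2$ into itself, and so has a fixed point. This point satisfies $ru+sv=2\pi i$, and $\Re u>0$ because $s\Im\omega(u)>0$.

Now we apply Theorem~\ref{thm:Y} to $X$ at $(z(u),u)$. It shows that $K_{r/s}$ is hyperbolic. The circles $O_a$ contribute as in the previous proof, so
\[
\Vol(K_{r/s})+i\CS(K_{r/s})\equiv\Omega(u)-\frac{uv}{4i}-\frac\pi2\lambda(\gamma)\mod\pi^2i\Z.
\]
Since $\Omega(u)=H(u)/i-\pi u$, the corollary follows.
\end{proof}

\end{document}
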